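\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\ve}{\mathbf{e}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}

\title{Divisibility Testing and Constant Degree Factors of Sparse Polynomials\\ in Deterministic Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

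\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial time algorithm that decides whether a polynomial of constant degree divides a sparse polynomial over $\bQ$. The number of variables, the individual degrees of the sparse polynomial and the size of the coefficients are unrestricted. The best previous bound was the quasipolynomial one of Forbes (FOCS 2015), and polynomial time was open even for quadratic divisors.

As a consequence, all constant degree factors of a sparse polynomial can be computed in deterministic polynomial time. This improves the quasipolynomial algorithms of Kumar, Ramanathan and Saptharishi (SODA 2024) and of Dutta, Sinhababu and Thierauf (2024).

The main ingredient is a locality theorem in characteristic zero: if the divisor has many monomials in disjoint sets of variables, then every monomial of the quotient is close to a monomial of the dividend.
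\end{abstract}

\tableofcontents

\section{Introduction}

Polynomial factorization is one of the basic algorithmic problems of algebra. With randomness, it can be solved efficiently even when the input is an algebraic circuit or a black box \cite{Kal89, KT90}. For general circuits, removing the randomness is equivalent to derandomizing polynomial identity testing (PIT) \cite{KSS15}. It is therefore natural to study classes where PIT is already solved.

The simplest such class is that of \emph{sparse polynomials}, which are given by the list of their terms. Their factorization has been studied since the work of von zur Gathen and Kaltofen \cite{GK85}, yet the fastest known deterministic algorithm takes subexponential time \cite{BKRSS25}. Attention has thus turned to special factors. The works \cite{KRS24, DST24} compute all factors of \emph{constant degree} in quasipolynomial time.

In \cite{DST24}, only one step needs more than polynomial time: deciding which of the candidate factors really divide the input. This step is the following problem.

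\begin{problem}[Sparse divisibility testing]\label{prob:div}
Fix $\delta \in \bN$. Given $f \in \bQ[x_1, \dots, x_n]$ with at most $s$ terms and degree at most $d$, and a nonzero $g \in \bQ[x_1, \dots, x_n]$ of degree at most $\delta$, decide whether $g$ divides $f$.
\end{problem}

Saha, Saptharishi and Saxena \cite{SSS13} solved Problem~\ref{prob:div} in deterministic polynomial time for $\delta = 1$. Forbes \cite{For15} solved it in time $(snd)^{O(\delta \log s)}$ for every $\delta$. Dutta, Sinhababu and Thierauf \cite{DST24} point out that no polynomial time algorithm is known even for $\delta = 2$, and the problem reappears as a bottleneck in \cite{BKRS26}.

In this work, we solve Problem~\ref{prob:div} in deterministic polynomial time for every constant $\delta$. We first explain the structural question behind it.

\subsection{Divisibility and the monomials of the quotient}

Suppose that $f = gq$. If we knew a small set of monomials containing those of $q$, we could find $q$ by solving a linear system. An obvious guess is that the monomials of $q$ lie close to those of $f$. The identity
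\begin{equation}\label{eq:example}
Y^t - Z^t = (Y - Z) \sum_{i=0}^{t-1} Y^i Z^{t-1-i}, \qquad Y = y_1 + \dots + y_m, \quad Z = z_1 + \dots + z_m,
\end{equation}
shows that this can fail. The middle terms of the quotient have exponent vectors at $\ell_1$-distance about $t$ from every exponent vector of the left side.

In this example, however, the dividend has $2\binom{m+t-1}{t}$ terms. We prove that such a price must always be paid, provided the divisor is spread over many variables in the following sense.

\begin{definition}[Matchings]\label{def:matching}
Let $g$ be a nonzero polynomial. A \emph{matching of size $\nu$} in $g$ is a list of $\nu$ monomials occurring in $g$, each of degree $\deg g$, no two of which share a variable. A nonzero constant is regarded as having matchings of every size.
\end{definition}

\subsection{Our Results}

Throughout, $n$, $s$ and $d$ are as in Problem~\ref{prob:div}, and $b$ bounds the bit length of the input coefficients. In running times we take these parameters to be at least $2$.

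\begin{theorem}[Divisibility testing]\label{thm:main}
For every $\delta$, there is a deterministic algorithm that solves Problem~\ref{prob:div} with $(nsdb)^{O_\delta(1)}$ bit operations.
\end{theorem}

Together with the reduction of \cite{DST24}, this gives the following.

\begin{corollary}[Constant degree factors]\label{cor:factors}
For every $\delta$, there is a deterministic polynomial time algorithm that takes a nonzero sparse polynomial $f \in \bQ[x_1, \dots, x_n]$ and outputs all irreducible factors of $f$ of degree at most $\delta$, with their multiplicities.
\end{corollary}

Our main technical result holds over every field of characteristic zero. Its bound depends neither on the degree of $f$ nor on the coefficients. We use the constants
\[
A_\delta := 48^\delta \, \delta!, \qquad B_\delta := \delta A_\delta, \qquad C_\delta := 100\, \delta^2 B_\delta,
\]
which we have not tried to optimize.

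\begin{theorem}[Locality of quotients]\label{thm:locality}
Let $f = gq$, where $f, g, q$ are nonzero homogeneous polynomials over a field of characteristic zero. Suppose that $f$ has at most $s$ terms, and that $g$ has degree $\delta \geq 1$ and a matching of size $\nu$. Let $k \geq 1$ be an integer such that
\[
\Big( \frac{\nu}{100 B_\delta k} \Big)^k > 2s.
\]
Then every exponent vector of $q$ is within $\ell_1$-distance $2 B_\delta k$ of an exponent vector of $f$.
\end{theorem}

Identity \eqref{eq:example}, with $t$ at most a small constant times $m$, shows that the radius is optimal up to a constant factor. The identity $\sum_j x_j^p = (\sum_j x_j)^p$ shows that the theorem fails in large characteristic $p$.

\subsection{Proof overview}

We may assume that $g$ is irreducible. Let $m$ be the number of variables occurring in $g$. The first three steps treat the case where $m$ exceeds a large multiple of $\log s$. The last step treats the other case.

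\paragraph{Step 1: Multiplication in a box.}
Discard all monomials in which some exponent exceeds a given cap. We show that multiplication by a polynomial with a large matching remains injective on polynomials whose exponents are small compared with the total capacity (Lemma~\ref{lem:injective}).

The proof is an induction on the degree. Suppose that $gh$ vanishes in the box. A commutator identity shows that a long product of the polynomials $x_j \partial_j g$ also kills $h$. Stopping just before the product vanishes, we find a nonzero element that is killed by many of the partial derivatives $\partial_j g$ at once. A generic combination of these has smaller degree and still has a large matching.

\paragraph{Step 2: Locality.}
Let $\beta$ be an exponent vector of $q$ that is as far as possible from those of $f$. We put the corner of a box at $\beta$, and then raise the caps on the variables of a small random part of the matching. A monomial of $f$ can enter the box only if many prescribed variables were all chosen. This is so unlikely that we can avoid all $s$ monomials, and then $gq$ vanishes in the box. Since $\beta$ is extremal, the part of $q$ inside the box stays close to $\beta$. This contradicts Step 1.

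\paragraph{Step 3: Short certificates.}
The divisor need not have a large matching, as $x_0(x_1 + \dots + x_m) + 1$ shows. It acquires one when some variables are moved into the coefficient field, but Step 2 then says nothing about the exponents of those variables.

To get around this, we take a low degree polynomial $p$ that vanishes on the exponents we do control. The operator $p(x_1 \partial_1, \dots, x_n \partial_n)$ kills $q$. The commutator identity turns this into an equation $uf = gv$, where $u$ has low degree and is not a multiple of $g$, and where $v$ is supported near $f$ in \emph{all} variables. Such an equation certifies that $g \mid f$, and it can be found by linear algebra.

\paragraph{Step 4: Few variables.}
When $m = O(\log s)$, the remainder $H$ of $f$ modulo $g$ may still have $d^{\Omega(m)}$ terms, so we cannot expand it. Instead we integrate $H^2$ against a positive weight. The weight is chosen so that integration by parts gives division-free recurrences among only $2^{O(m)}$ neighbouring moments. These let us walk to any moment we need.

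\subsection{Contributions and comparison with previous works}

Our contributions are the polynomial time divisibility test with its application to factoring, the locality theorem with the injectivity lemma behind it, and an identity test for $O(\log s)$ variables (Proposition~\ref{prop:logvariate}).

\paragraph{Comparison with \cite{SSS13} and \cite{For15}.}
Both works reduce divisibility to PIT. For linear divisors, the resulting polynomials have small read-once oblivious branching programs. Forbes showed that this is no longer so for quadratic divisors. He used shifted partial derivatives to find a monomial in $O(\log s)$ variables after a translation, and the search for this monomial costs $n^{O(\log s)}$. We do not search over sets of variables. We use the fact that a single known polynomial $g$ is involved, and the more variables it has, the smaller our certificate degree becomes. On the other hand, Forbes also obtains hitting sets for sums of powers of many different polynomials, and we do not.

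\paragraph{Origins of the tools.}
For a linear form and nonnegative exponents, Lemma~\ref{lem:injective} is a weak version of the classical rank theorem for inclusion matrices \cite{Got66} and of the Lefschetz property of monomial complete intersections \cite{Sta80}. We need it for a given polynomial of any bounded degree, which may be very singular, and in a range that is linear in the size of the matching. The commutator identity is the standard formula for the principal symbol of a differential operator. Step 3 uses a lemma of Ax \cite{Ax71} in the form given by Rosenlicht \cite{Ros76}. Testing an identity over $\bQ$ by computing a sum of squares is a known idea, see \cite{AJS09}. Computing integrals through recurrences and reductions modulo derivatives goes back to the holonomic method \cite{Zei90, BLS13}.

\subsection{Related work}

\paragraph{Sparse factorization.}
When $f$ has bounded individual degree, much more is known \cite{Vol17, BSV20, CS26}. In particular, Chuyoon and Shpilka \cite{CS26} find all sparse divisors in polynomial time. For general sparse $f$, the work \cite{BKRS26} computes in quasipolynomial time a list that contains the factors of bounded individual degree.

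\paragraph{Sums of powers.}
Polynomial size hitting sets were recently constructed for polynomials with few linearly independent partial derivatives \cite{BLMSSS26}. This does not cover powers of a quadric of large rank, whose spaces of derivatives are too big. Shpilka and Tal \cite{ST26} treat sums of powers of sparse polynomials when the exponent is large. The exponents that arise in Problem~\ref{prob:div} are arbitrary.

\section{Preliminaries}

Throughout, $\bF$ and $\bK$ are fields of characteristic zero, and $\bN$ contains $0$. For $\gamma \in \bZ^n$, we write $|\gamma| := \sum_j |\gamma_j|$, and $\gamma^+$ is the vector with entries $\max(\gamma_j, 0)$. Vectors are compared coordinatewise, and $\ve_j$ is the $j$-th unit vector.

The \emph{support} $\supp h$ of a Laurent polynomial $h$ is its set of exponent vectors. For $h \neq 0$, we put $\|h\| := \max \{ |\gamma| : \gamma \in \supp h \}$. Note that $\|h h'\| \leq \|h\| + \|h'\|$.

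\subsection{Euler operators}

Let $\partial_j := \partial / \partial x_j$ and $\theta_j := x_j \partial_j$. For $p \in \bK[w_1, \dots, w_n]$, the operator $p(\theta) := p(\theta_1, \dots, \theta_n)$ multiplies $x^\gamma$ by $p(\gamma)$. Hence it never enlarges supports, and $p(\theta) h = 0$ whenever $p$ vanishes on $\supp h$.

\begin{lemma}[Commutator identity]\label{lem:commutator}
Let $p$ have degree $D$ and top homogeneous part $\bar p$. For all Laurent polynomials $g$ and $h$,
\[
\sum_{i=0}^{D} (-1)^i \binom{D}{i} g^i \, p(\theta)\big( g^{D-i} h \big) = D! \; \bar p(\theta_1 g, \dots, \theta_n g) \, h .
\]
\end{lemma}

\begin{proof}
For an operator $T$, let $\ad(T) := Tg - gT$, where $g$ acts by multiplication. The left side is $\ad^D(p(\theta))$ applied to $h$. The map $\ad$ is a derivation of the algebra of operators. It sends $\theta_j$ to multiplication by $\theta_j g$, and it kills multiplication operators. By the Leibniz rule, $\ad^D$ kills every product of fewer than $D$ of the $\theta_j$, and it sends $\theta_{j_1} \cdots \theta_{j_D}$ to multiplication by $D! \prod_i (\theta_{j_i} g)$.
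\end{proof}

\subsection{Results from the literature}

The first result concerns K\"ahler differentials.

\begin{proposition}[{\cite[Proposition 4]{Ros76}}]\label{prop:ax}
Let $\bE \subseteq \bL$ be fields of characteristic zero. Let $c_1, \dots, c_t \in \bE$ be linearly independent over $\bQ$, and let $u_1, \dots, u_t \in \bL$ be nonzero. If $\sum_i c_i \, du_i / u_i = 0$ in $\Omega_{\bL / \bE}$, then every $u_i$ is algebraic over $\bE$.
\end{proposition}

The second is the main reduction of \cite{DST24}, specialized to sparse polynomials.

\begin{theorem}[\cite{DST24}]\label{thm:dst}
Fix $\delta$. The irreducible factors of degree at most $\delta$ of a nonzero sparse $f \in \bQ[x_1, \dots, x_n]$, with their multiplicities, can be computed in deterministic polynomial time, given an oracle that decides whether a polynomial of degree at most $\delta$ divides a derivative $\partial_j^l f$, where $l \geq 0$.
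\end{theorem}

If $f$ itself has degree at most $\delta$, each oracle query is a linear system of size $n^{O(\delta)}$. So polynomials of constant degree can be factored in deterministic polynomial time.

\section{Multiplication in a Box}

\begin{definition}[Vanishing in a box]
Let $\kappa \in \bZ^n$. For a Laurent polynomial $h$, we write $h \equiv_\kappa 0$ if no $\gamma \in \supp h$ satisfies $\gamma \leq \kappa$.
\end{definition}

The Laurent polynomials with $h \equiv_\kappa 0$ form a vector space. It is closed under multiplication by ordinary polynomials and under the operators $p(\theta)$.

\begin{lemma}[Injectivity]\label{lem:injective}
Let $g \in \bK[x_1, \dots, x_n]$ have degree $\delta \geq 0$ and a matching of size $\nu \geq 1$. Let $K \geq A_\delta$ be an integer, and let $\kappa \in \bZ^n$ have all entries at least $K$. If a Laurent polynomial $h$ satisfies
\[
h \not\equiv_\kappa 0 \qquad \text{and} \qquad \|h\| \leq K \nu / A_\delta,
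\]
then $gh \not\equiv_\kappa 0$.
\end{lemma}

\begin{proof}
We use induction on $\delta$. For $\delta = 0$, the polynomial $g$ is a nonzero constant and the claim is clear. Let $\delta \geq 1$, and suppose that $gh \equiv_\kappa 0$.

Choose one variable from each monomial of the matching. Let $I$ be the set of their indices, and for $j \in I$ let $x^{\mu_j}$ be the monomial from which $x_j$ was chosen. Put $L := K\nu / A_\delta$ and $t := \lfloor 2L/\nu \rfloor + 1$. Since $L \geq \nu$, we have
\[
t\nu/2 > L \qquad \text{and} \qquad 2t - 1 \leq 5L/\nu .
\]

\emph{Long products kill $h$.} Let $I' \subseteq I$ have at least $\nu/2$ elements. Every $\gamma \in \supp h$ has $|\gamma| \leq L$, so $|\gamma_j| < t$ for some $j \in I'$. Therefore
\[
p := \prod_{j \in I'} \ \prod_{i = -(t-1)}^{t-1} (w_j - i)
\]
vanishes on $\supp h$. Apply Lemma~\ref{lem:commutator} to this $p$. The term $i = D$ is zero because $p(\theta) h = 0$. All other terms vanish in the box because $gh \equiv_\kappa 0$. As $D! \neq 0$ in $\bK$, we obtain
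\begin{equation}\label{eq:long}
\prod_{j \in I'} (\theta_j g)^{2t-1} \cdot h \equiv_\kappa 0 .
\end{equation}

\emph{The last nonzero product.} Choose $\alpha \in \{0, \dots, 2t-1\}^I$ with $|\alpha|$ as large as possible subject to
\[
h_1 := \prod_{j \in I} (\theta_j g)^{\alpha_j} \cdot h \not\equiv_\kappa 0 .
\]
Let $I_1 := \{ j \in I : \alpha_j < 2t - 1 \}$. By \eqref{eq:long}, we have $|I_1| > \nu/2$. By maximality,
\begin{equation}\label{eq:killed}
x_j \cdot \partial_j g \cdot h_1 \equiv_\kappa 0 \qquad \text{for all } j \in I_1 .
\end{equation}
Since $A_\delta = 48 \delta A_{\delta - 1}$, we also have
\begin{equation}\label{eq:norm}
\|h_1\| \leq L + \delta \nu (2t-1) \leq 6 \delta L = \frac{K \nu}{8 A_{\delta - 1}} .
\end{equation}

\emph{Removing the factors $x_j$.} Fix $\gamma \in \supp h_1$ with $\gamma \leq \kappa$. By \eqref{eq:norm}, at most $\nu/8$ indices $j$ satisfy $\gamma_j = \kappa_j$. So the set $I_2 := \{ j \in I_1 : \gamma_j < \kappa_j \}$ has size $\nu' > \nu/4$. Put $\kappa' := \kappa - \sum_{j \in I_2} \ve_j$. Then $\gamma \leq \kappa'$, so $h_1 \not\equiv_{\kappa'} 0$. If $\eta \leq \kappa'$ and $j \in I_2$, then $\eta + \ve_j \leq \kappa$. Hence \eqref{eq:killed} gives
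\[
\partial_j g \cdot h_1 \equiv_{\kappa'} 0 \qquad \text{for all } j \in I_2 .
\]

\emph{Lowering the degree.} Consider $g' := \sum_{j \in I_2} v_j \, \partial_j g$ with $v_j \in \bK$. For $j \in I_2$, the coefficient of $x^{\mu_j}/x_j$ in $g'$ is a linear form in $v$ in which $v_j$ has a nonzero coefficient. Since $\bK$ is infinite, we can choose $v$ so that all these monomials occur in $g'$. Then $g'$ has degree $\delta - 1$ and a matching of size $\nu'$, and $g' h_1 \equiv_{\kappa'} 0$.

All entries of $\kappa'$ are at least $K' := K - 1$, and $K' \geq K/2 \geq A_{\delta-1}$. By \eqref{eq:norm}, we have $\|h_1\| \leq K' \nu' / A_{\delta - 1}$. This contradicts the induction hypothesis.
\end{proof}

\section{Locality of Quotients}

We now prove that a monomial of the quotient cannot be far from the dividend.

\begin{proof}[Proof of Theorem~\ref{thm:locality}]
Let $S := \supp f$ and $B := B_\delta$. By homogeneity,
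\begin{equation}\label{eq:balance}
|(a - \gamma)^+| = |(\gamma - a)^+| + \delta \qquad \text{for all } a \in S \text{ and } \gamma \in \supp q .
\end{equation}
So it suffices to prove that
\[
R := \max_{\gamma \in \supp q} \ \min_{a \in S} |(a - \gamma)^+|
\]
is smaller than $Bk$. Suppose that $R \geq Bk$, and let $\beta \in \supp q$ attain the maximum. Put
\[
K := \lfloor R / (\delta k) \rfloor, \qquad \ell := 8Bk, \qquad \varepsilon := 2\ell / \nu .
\]
Then $K \geq A_\delta$ and $\delta k K \leq R \leq 2 \delta k K$. Writing $\mathrm{e}$ for Euler's number, we have $2 \mathrm{e} \varepsilon < 100 B k / \nu$. So the hypothesis gives $2 \mathrm{e} \varepsilon < 1$ and $(2 \mathrm{e} \varepsilon)^k < 1/(2s)$.

\emph{Choosing the box.} Select each monomial of the matching independently with probability $\varepsilon$. Let $J$ be the set of indices of the variables in the selected monomials, and let $J^c$ be its complement. For $a \in S$, define
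\[
\omega_a(j) := \min\big( K, \max(a_j - \beta_j, 0) \big), \qquad \omega_a(T) := \sum_{j \in T} \omega_a(j),
\]
and let $\Omega_a$ be the sum of $\omega_a(j)$ over all $j$. Call $a$ \emph{bad} if $\omega_a(J) \geq \max(R, \Omega_a / 2)$.

Fix $a$, and put $X := \omega_a(J) / (\delta K)$ and $\tau := \max(R, \Omega_a/2) / (\delta K)$. Then $X$ is a sum of independent random variables with values in $[0,1]$, one for each monomial of the matching. Its mean is at most $2 \varepsilon \tau$, and $\tau \geq k$. By the Chernoff bound,
\[
\Pr[a \text{ is bad}] = \Pr[X \geq \tau] \leq (2 \mathrm{e} \varepsilon)^\tau \leq (2 \mathrm{e} \varepsilon)^k < \frac{1}{2s} .
\]
The number of selected monomials has mean $2\ell$ and variance at most $2\ell$. By Chebyshev's inequality, it is smaller than $\ell$ with probability at most $2/\ell \leq 1/2$. We can therefore fix an outcome in which at least $\ell$ monomials are selected and no $a \in S$ is bad. Let
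\[
\kappa := \beta + K \sum_{j \in J} \ve_j .
\]

\emph{The dividend vanishes in the box.} Suppose that $a \in S$ and $a \leq \kappa$. Then $(a - \beta)^+$ is supported on $J$ and has entries at most $K$. Hence $\omega_a(J) = \Omega_a = |(a - \beta)^+| \geq R$, and $a$ is bad. This shows that $f \equiv_\kappa 0$.

\emph{Inside the box, the quotient stays near $\beta$.} Let $\gamma \in \supp q$ with $\gamma \leq \kappa$. By the definition of $R$ and by \eqref{eq:balance}, there is an $a \in S$ such that both $|(a - \gamma)^+|$ and $|(\gamma - a)^+|$ are at most $R$.

For $j \in J^c$ we have $\gamma_j \leq \beta_j$, so $\omega_a(j) \leq \max(a_j - \gamma_j, 0)$. Thus $\omega_a(J^c) \leq R$. As $a$ is not bad, either $\omega_a(J) < R$ or $\omega_a(J) < \omega_a(J^c)$. In both cases $\omega_a(J) < R$.

For $j \in J$ we have $\gamma_j - \beta_j \leq K$, and therefore
\[
\max(\gamma_j - \beta_j, 0) \leq \max(\gamma_j - a_j, 0) + \omega_a(j) .
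\]
Summing over $J$ gives $|(\gamma - \beta)^+| \leq 2R$. Since $|\gamma| = |\beta|$, we conclude that
\begin{equation}\label{eq:near}
|\gamma - \beta| \leq 4R .
\end{equation}

\emph{The contradiction.} Let $q_0$ be the sum of the terms of $q$ whose exponent is at most $\kappa$. It is nonzero, since it contains the term with exponent $\beta$. As $f \equiv_\kappa 0$ and $q - q_0 \equiv_\kappa 0$, we have $g q_0 \equiv_\kappa 0$.

View $q_0$ as a polynomial in the variables $x_{J^c}$ with coefficients in $\bK[x_J]$, where $\bK$ is the base field. Let $x_{J^c}^\eta$ be one of its monomials of least degree, and let $h_0 \neq 0$ be its coefficient. Let $g_0$ be obtained from $g$ by setting $x_{J^c} = 0$. The coefficient of $x_{J^c}^\eta$ in $g q_0$ is then $g_0 h_0$. Since $\eta \leq \kappa|_{J^c}$, no exponent of $g_0 h_0$ is at most $\kappa|_J$.

Put $h := h_0 / \prod_{j \in J} x_j^{\beta_j}$ and $\kappa_0 := (K, \dots, K) \in \bZ^J$. We have shown that $h \not\equiv_{\kappa_0} 0$ and $g_0 h \equiv_{\kappa_0} 0$. By \eqref{eq:near},
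\[
\|h\| \leq 4R \leq 8 \delta k K = K \ell / A_\delta .
\]
The selected monomials all occur in $g_0$, so $g_0$ has degree $\delta$ and a matching of size $\ell$. This contradicts Lemma~\ref{lem:injective}.
\end{proof}

\section{Divisors with Many Variables}

In this section we turn locality into a short certificate of divisibility.

\subsection{Finding a matching}

For a set $W$ of variables, we may view a polynomial over $\bF$ as a polynomial in $x_W$ over the field $\bF(x_j : j \notin W)$. Its support is then the projection of the original support to the coordinates in $W$.

\begin{lemma}\label{lem:matching}
Let $g$ be a polynomial of degree at most $\delta$ in which exactly $m \geq 1$ variables occur. There is a set $W$ of these variables such that $g$, as a polynomial in $x_W$, has positive degree and a matching of size at least $m / \delta^2$.
\end{lemma}

\begin{proof}
Start with all $m$ variables, and take a matching of $g$ in $x_W$ that is maximal under inclusion. If it has size at least $m/\delta^2$, stop. Otherwise, remove its variables from $W$ and repeat.

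Each round removes fewer than $m/\delta$ variables. By maximality, every monomial of top degree loses a variable, so the degree of $g$ in $x_W$ drops. After $i \leq \delta$ rounds, the set $W$ is still nonempty, so this degree is positive. It is also at most $\delta - i$. Hence the process stops after fewer than $\delta$ rounds.
\end{proof}

\subsection{Independence of the Euler derivatives}

The next lemma will ensure that our certificate is not trivial. In geometric terms, it bounds from below the dimension of the image of the logarithmic Gauss map.

\begin{lemma}\label{lem:gauss}
Let $g \in \bK[x_W]$ be irreducible, with a matching of size $\nu \geq 3$. There is a set $I \subseteq W$ with $|I| \geq \nu - 2$ such that the polynomials $\theta_j g$, $j \in I$, are algebraically independent over $\bK$ modulo $g$.
\end{lemma}

\begin{proof}
Let $\bL$ be the fraction field of $\bK[x_W]/(g)$. It has transcendence degree $|W| - 1$ over $\bK$, and every $x_j$ is nonzero in it. Let $y_j \in \bL$ be the class of $\theta_j g$, and let $\bE := \bK(y_j : j \in W)$. We must show that $\bE$ has transcendence degree at least $\nu - 2$ over $\bK$.

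Let $t$ be the dimension of the $\bQ$-span of the $y_j$. Suppose that $\sum_j v_j y_j = 0$ with $v \in \bQ^W$. Then $\sum_j v_j \theta_j g$ is a multiple of $g$ of degree at most $\deg g$, so it is a scalar multiple of $g$. This means that $\langle v, \mu \rangle$ is the same for all $\mu \in \supp g$. The $\nu$ exponent vectors of the matching are linearly independent, so $v$ satisfies $\nu - 1$ independent linear conditions. Hence $t \geq \nu - 1$.

Let $c_1, \dots, c_t$ be a $\bZ$-basis of the additive group generated by the $y_j$. Write $y_j = \sum_i \lambda_{ij} c_i$, where the integer matrix $(\lambda_{ij})$ has rank $t$. Put $u_i := \prod_j x_j^{\lambda_{ij}} \in \bL$. Differentiating the relation $g = 0$ gives
\[
0 = \sum_{j} y_j \frac{dx_j}{x_j} = \sum_{i=1}^t c_i \frac{du_i}{u_i} \qquad \text{in } \Omega_{\bL/\bE} .
\]
By Proposition~\ref{prop:ax}, every $u_i$ is algebraic over $\bE$.

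Complete the rows of $(\lambda_{ij})$ to a basis of $\bQ^W$ with $|W| - t$ unit vectors, and adjoin the corresponding variables to $\bE$. Every $x_j$ has a positive power that is a Laurent monomial in these variables and the $u_i$. So $\bL$ is algebraic over the resulting field. It follows that $\bE$ has transcendence degree at least $(|W| - 1) - (|W| - t) \geq \nu - 2$.
\end{proof}

\subsection{Short certificates}

Given $g$, let $\Delta_r$ be the set of exponent vectors of the monomials of degree at most $r$ in the variables occurring in $g$.

\begin{theorem}[Certificates of divisibility]\label{thm:certificate}
Let $g \in \bF[x_1, \dots, x_n]$ be irreducible of degree at most $\delta$, and suppose that exactly $m$ variables occur in $g$. Let $f \neq 0$ have at most $s$ terms. Let $k \geq 1$ be an integer such that $\Lambda := m / (C_\delta k)$ satisfies $\Lambda \geq 2$ and $\Lambda^k > 2s$, and put $r := 5 \delta B_\delta k$.

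Then $g$ divides $f$ if and only if there are polynomials $u$ and $v$ with
\[
uf = gv, \qquad g \nmid u, \qquad \supp u \subseteq \Delta_r, \qquad \supp v \subseteq \supp f + \Delta_r .
\]
\end{theorem}

\begin{proof}
If $u$ and $v$ exist, then $g \mid f$ because $g$ is prime. Conversely, let $f = gq$, and write $B := B_\delta$.

Take $W$ from Lemma~\ref{lem:matching}, and let $\bK := \bF(x_j : j \notin W)$. In $\bK[x_W]$, the polynomial $g$ has some degree $\delta' \in [1, \delta]$ and a matching of size
\[
\nu \geq m/\delta^2 = 100 B k \Lambda .
\]
It is irreducible there by Gauss's lemma.

Homogenize $f$, $g$ and $q$ in $\bK[x_W]$ with a new variable. This preserves the equation $f = gq$, the matching and the numbers of terms. Since $B_{\delta'} \leq B$, Theorem~\ref{thm:locality} applies with our value of $k$. So every exponent vector of $q$, restricted to $W$, is within distance $\rho := 2Bk$ of the restriction of an exponent vector of $f$.

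Take $I \subseteq W$ from Lemma~\ref{lem:gauss}. Its size $N$ satisfies $N \geq \nu/2 \geq 50 B k \Lambda$. Let $P \subseteq \bN^I$ be the projection of $\supp q$. Counting absolute values and signs separately, we get
\[
|P| \leq s \, 2^\rho \binom{N + \rho}{\rho} .
\]
Put $D_0 := 2\rho + k$. Then $D_0 \leq 5Bk$, so $N/D_0 \geq \Lambda$, and
\[
\binom{N + D_0}{D_0} \Big/ \binom{N + \rho}{\rho} = \prod_{i = \rho + 1}^{D_0} \Big( 1 + \frac{N}{i} \Big) \geq \Lambda^{\rho + k} > 2^\rho s .
\]
Hence some nonzero $p \in \bQ[w_j : j \in I]$ of degree $D \leq D_0$ vanishes on $P$. We have $D \geq 1$, as $P$ is nonempty, and $p(\theta) q = 0$.

Define
\[
u := D! \; \bar p(\theta_j g : j \in I), \qquad v := \sum_{i=0}^{D-1} (-1)^i \binom{D}{i} g^i \, p(\theta) \big( g^{D-1-i} f \big) .
\]
Lemma~\ref{lem:commutator} with $h = q$ says that $uq = v$, and so $uf = gv$. By the choice of $I$, the polynomial $u$ is not a multiple of $g$. Finally, $p(\theta)$ does not enlarge supports and $\delta D \leq r$. This gives both conditions on the supports.
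\end{proof}

\begin{corollary}\label{cor:many}
Problem~\ref{prob:div} can be solved with $(nsdb)^{O_\delta(1)}$ bit operations when $g$ is irreducible and the number $m$ of variables occurring in $g$ is at least $2 C_\delta (\log_2 s + 2)$.
\end{corollary}

\begin{proof}
We may assume that $f \neq 0$. Let $k$ be the least positive integer with $(m / (C_\delta k))^k > 2s$. The integer $\lfloor \log_2 s \rfloor + 2$ has this property. So $k$ exists and is at most this integer, and $\Lambda := m/(C_\delta k)$ is at least $2$. By minimality, $\Lambda^{k-1} \leq 2s$, and hence $\Lambda^k \leq 2sm$.

With $r$ as in Theorem~\ref{thm:certificate}, we have $m/r = 20 \delta \Lambda$. Therefore
\[
|\Delta_r| = \binom{m + r}{r} \leq \big( \mathrm{e} (1 + 20 \delta \Lambda) \big)^r \leq \Lambda^{O_\delta(k)} \leq (2sm)^{O_\delta(1)} .
\]
So $uf = gv$, with the supports prescribed in Theorem~\ref{thm:certificate}, is a homogeneous linear system of polynomial size in the coefficients of $u$ and $v$. Compute a basis of its solutions. For each basis element, decide whether $g \mid u$, which is a linear system in at most $|\Delta_r|$ unknowns. By Theorem~\ref{thm:certificate}, $g$ divides $f$ exactly when some basis element has $g \nmid u$.
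\end{proof}

\section{Divisors with Few Variables}

This section is the only place where we use that $\bQ$ is an ordered field.

\subsection{An identity test from moments}

\begin{proposition}\label{prop:logvariate}
Fix $\delta \geq 1$ and $l \geq 0$. Suppose we are given $F \in \bZ[x_1, \dots, x_m, z_0, \dots, z_l]$ with at most $s$ terms and degree at most $d$, and $c_0, \dots, c_l \in \bZ[x_1, \dots, x_m]$ of degree at most $\delta$, all with coefficients of at most $b$ bits. We can decide whether
\[
H := F(x, c_0(x), \dots, c_l(x))
\]
is zero with $2^{O(m)} (sdb)^{O(1)}$ bit operations. The implied constants depend only on $\delta$ and $l$.
\end{proposition}

\begin{proof}
Let $D := \delta + 1$ and $\mathcal{W} := \{0, \dots, \delta\}^m$. Define a linear map $\pi : \bZ[x] \to \bZ[x]$ by
\[
\pi(x^a) = x^a \quad (a \in \mathcal{W}), \qquad \pi(x^{a + D \ve_j}) = (a_j + 1) \, \pi(x^a) \quad (a \in \bN^m) .
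\]
These rules act on each coordinate separately, so they are consistent. We have $\pi(x^a) = \lambda_a x^{a \bmod D}$ for an integer $\lambda_a$ with $1 \leq \lambda_a \leq |a|!$. By linearity,
\begin{equation}\label{eq:parts}
\pi(x_j^D Q) = \pi(Q + \theta_j Q) \qquad \text{for all } Q \in \bZ[x] .
\end{equation}

\emph{Positivity.} Let $\phi := \exp(-\sum_j x_j^D / D)$. Integration by parts on $[0, \infty)^m$ gives
\[
\int x^{a + D \ve_j} \phi = (a_j + 1) \int x^a \phi ,
\]
and so $\int Q \phi = \int \pi(Q) \phi$ for every $Q$. If $H \neq 0$, then $\int H^2 \phi > 0$. Thus $H = 0$ if and only if $\pi(H^2) = 0$.

For $\sigma \in \bN^{l+1}$, write $c^\sigma := \prod_i c_i^{\sigma_i}$ and
\[
M(a, \sigma) := \pi(x^a c^\sigma) .
\]
This is a vector of $D^m$ integers. Expanding $F^2$ expresses $\pi(H^2)$ as a linear combination of at most $s^2$ vectors $M(a, \sigma)$ with $|a|, |\sigma| \leq 2d$. It remains to compute these vectors.

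\emph{Recurrences.} Write $c_i = \sum_\mu c_{i,\mu} x^\mu$. The definition of $M$, and \eqref{eq:parts} with $Q = x^a c^\sigma$, give
\begin{align}
M(a, \sigma + \ve_i) &= \sum_\mu c_{i,\mu} \, M(a + \mu, \sigma), \label{eq:rec1} \\
M(a + D \ve_j, \sigma) &= (a_j + 1) \, M(a, \sigma) + \sum_{i : \sigma_i > 0} \sigma_i \sum_\mu \mu_j \, c_{i,\mu} \, M(a + \mu, \sigma - \ve_i) . \label{eq:rec2}
\end{align}
The \emph{table at $a$} consists of the vectors $M(a + \gamma, \sigma)$ with $\gamma \in \bN^m$, $|\gamma| \leq (m+1)\delta$ and $|\sigma| \leq 2d$. It has at most $2^{m + (m+1)\delta} (2d+1)^{l+1}$ entries. Its \emph{core} consists of the entries with $\gamma \in \mathcal{W}$.

If $\gamma \notin \mathcal{W}$, then $\gamma_j \geq D$ for some $j$. Apply \eqref{eq:rec2} with $a + \gamma - D\ve_j$ in place of $a$. Since $|\mu| < D$, this expresses $M(a + \gamma, \sigma)$ through entries $M(a + \gamma', \sigma')$ with $\gamma' \in \bN^m$, $|\gamma'| < |\gamma|$ and $\sigma' \leq \sigma$. So, for any $t \leq 2d$, the core entries with $|\sigma| \leq t$ determine all entries with $|\sigma| \leq t$, in order of increasing $|\gamma|$. We call this step \emph{completion}.

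\emph{The table at $0$.} The core entries with $\sigma = 0$ are $M(\gamma, 0) = x^\gamma$, and completion gives the other entries with $\sigma = 0$. Suppose that all entries with $|\sigma| \leq t$ are known. For $\gamma \in \mathcal{W}$ and $|\mu| \leq \delta$, we have $|\gamma + \mu| \leq (m+1)\delta$. So \eqref{eq:rec1} gives the core entries with $|\sigma| = t + 1$, and completion gives the rest.

\emph{Moving the table.} The core of the table at $a + \ve_j$ is contained in the table at $a$. One completion therefore moves the table by one unit step. After at most $2d$ steps we reach any required $a$.

Each vector stored along the way is an exact value $M(a', \sigma)$, where $x^{a'} c^\sigma$ has degree $O(d + m)$. By the bound on $\lambda_a$, its entries have bit length polynomial in $m$, $d$ and $b$. This gives the stated running time.
\end{proof}

\subsection{From remainders to identities}

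\begin{corollary}\label{cor:few}
Problem~\ref{prob:div} can be solved with $2^{O_\delta(m)} (nsdb)^{O_\delta(1)}$ bit operations when $g$ is irreducible and $m$ variables occur in $g$.
\end{corollary}

\begin{proof}
Say that the variables of $g$ are $x_1, \dots, x_m$. Group the terms of $f$ by their monomial in the remaining variables. Then $g$ divides $f$ if and only if it divides each of the resulting coefficients. After clearing denominators, we may thus assume that $f, g \in \bZ[x_1, \dots, x_m]$.

Write $g = \sum_{i=0}^l c_i x_1^i$, where $1 \leq l \leq \delta$, the $c_i$ do not involve $x_1$, and $c_l \neq 0$. Let $z_0, \dots, z_l$ be new variables. Pseudo-division with respect to $x_1$ gives $F \in \bZ[x, z]$ such that
\[
z_l^d f \equiv F \pmod{\textstyle\sum_i z_i x_1^i} \qquad \text{and} \qquad \deg_{x_1} F < l .
\]
We compute $F$ one term of $f$ at a time. Each such division involves only the $l + 2$ variables $x_1, z_0, \dots, z_l$. So $F$ has polynomially many terms and degree at most $2d$, and it is found in polynomial time.

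Substituting $z_i = c_i$ gives $c_l^d f \equiv F(x, c) \pmod g$. The prime $g$ does not divide $c_l$, and $F(x, c)$ has smaller degree in $x_1$ than $g$. Hence $g \mid f$ if and only if $F(x, c) = 0$. Proposition~\ref{prop:logvariate} decides this.
\end{proof}

\section{Divisibility Testing and Constant Degree Factors}

We now combine the two cases and prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $g$ is irreducible, and that $m$ variables occur in it. If $m \geq 2 C_\delta (\log_2 s + 2)$, we apply Corollary~\ref{cor:many}. Otherwise $2^{O_\delta(m)} = s^{O_\delta(1)}$, and we apply Corollary~\ref{cor:few}.

In general, we factor $g$ in polynomial time, as explained after Theorem~\ref{thm:dst}. It suffices to test whether $g_1^t \mid f$ for each irreducible factor $g_1$ of $g$, where $t \leq \delta$ is its multiplicity. Choose a variable $x_j$ that occurs in $g_1$. Then $g_1 \nmid \partial_j g_1$. So if $g_1$ divides a nonzero polynomial with multiplicity $i \geq 1$, it divides its derivative in $x_j$ with multiplicity exactly $i - 1$. It follows that $g_1^t \mid f$ if and only if $g_1$ divides each of $f, \partial_j f, \dots, \partial_j^{t-1} f$. These polynomials have at most $s$ terms, and the irreducible case applies.
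\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factors}]
Every derivative $\partial_j^l f$ has at most $s$ terms and coefficients of polynomial bit length. So Theorem~\ref{thm:main} answers the oracle queries of Theorem~\ref{thm:dst} in polynomial time.
\end{proof}

\section{Conclusion}

We have shown that constant degree divisors of sparse polynomials over $\bQ$ can be recognized, and found, in deterministic polynomial time. Divisors with many variables leave little room for cancellation, and divisors with few variables admit short recurrences for moments. Both arguments give polynomial bounds at the threshold of $\log s$ variables.

The main remaining problem is to test divisibility by a sparse polynomial of unbounded degree. Our induction loses a factor at each degree, so it does not reach this case. It would also be interesting to know whether the quotient by a constant degree divisor always has $(nsd)^{O_\delta(1)}$ terms in characteristic zero. That would allow long division to replace both of our algorithms.

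\end{document}
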